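\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cc}{\mathbf c}
\newcommand{\K}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Tangential Wall Motion, Eddy Viscosity and Absence of Blow-up for the Navier--Stokes Equations}
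\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Navier--Stokes equations without body force in a smooth bounded container. The fluid adheres to the wall, which is at rest except on an arbitrarily small patch of each boundary component, where it slides tangentially. Given a ball of $H^1$ initial data of any radius, we construct a single smooth wall velocity for which all the corresponding solutions are global and smooth. A centered Gaussian wall velocity has the same effect with probability arbitrarily close to one. The mechanism is an eddy viscosity of any prescribed size, created in the whole container by the motion of the patch. The proof is a finite chain of singular limits, which involves streaming boundary layers, the Stokes drift of potential flows and the homogenization of shear drifts. In each limit, correctors turn the singular terms into a small perturbation of the Stokes operator, and this gives estimates in a subcritical space, uniformly in the initial datum.
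\end{abstract}

\section{Introduction}

This article is concerned with the influence of a moving wall on the regularity of a viscous flow. A basic idea in turbulence modeling is that small-scale agitation acts on the large scales as an additional viscosity. Since a large viscosity excludes singularities, one may hope that a suitable agitation, chosen without knowing the state of the fluid, prevents blow-up. This has been proved for models in which the agitation is inserted in the equation as a transport term. What can actually be applied to a fluid, however, is a force or a motion of the wall. The resulting eddies are then part of the solution: they stretch the vorticity, and they may be unstable. Our purpose is to prove the regularization for the unmodified equations, with an action on the wall only.

Let $\Omega\subset\R^3$ be a smooth bounded connected domain with boundary $\Gamma$ and inward unit normal $n$. We consider
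\begin{equation}\label{eq:NS}
 \partial_tu+(u\cdot\nabla)u+\nabla p=\Delta u,\qquad \dv u=0,\qquad u|_\Gamma=g,\qquad u(0)=u_0 .
\end{equation}
The wall velocity $g$ is tangential, so that no fluid enters or leaves. It is supported in a given open set $\Gamma_0\subset\Gamma$ which meets every component of $\Gamma$. If $\Gamma$ is connected, $\Gamma_0$ is any nonempty open patch. Leaving the details to Theorem~\ref{thm:main}, we prove the following.

\begin{theorem*}
For all $R,T>0$ there is a smooth tangential $g$, compactly supported in $(0,T)\times\Gamma_0$, such that the solution of \eqref{eq:NS} is global and smooth for every divergence-free $u_0\in H^1_0$ with $\|\nabla u_0\|_{L^2}\le R$. All these solutions are as close to rest as we wish at time $T$. One may also take for $g$ a centered Gaussian field, the conclusion then holding with probability arbitrarily close to one.
\end{theorem*}

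The essential point is that $g$ does not depend on $u_0$. We claim nothing about $g=0$, for which global regularity is, as far as we know, still open. With a smooth body force, singular solutions have recently been constructed, see~\cite{OpenAI,LeiRen}.

Regularization of the three-dimensional equations by small scales goes back to Flandoli and Luo~\cite{FL}, who added a transport noise to the vorticity equation on the torus. A deterministic version is given in~\cite{FHLN}. Agresti~\cite{Agresti} has treated transport noise in the velocity equation, and Agresti, Butori and Luongo~\cite{ABL} have treated Lie transport noise, which includes stretching, for logarithmically hyperdissipative equations. In a domain with boundary, Zhao~\cite{Zhao} has obtained a delay of blow-up by transport noise under Navier conditions, and has pointed out the obstacle raised by the no-slip condition. In all these works, the perturbation is a term added to the equation which acts on the unknown. We are not aware of a published result which gives global regularity on a large ball of data by a common wall motion, deterministic or random.

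A second line of work is the controllability problem of J.-L.~Lions. After the result of Coron, Marbach and Sueur~\cite{CMS} for Navier conditions, the no-slip case has just been solved by Huang, Liu and Zhuo~\cite{HLZ} and by Liao, L\"u, Wang and Zhang~\cite{LLWZ}. Huang, Liu, Zhang and Zhuo~\cite{HLZZ} have then obtained it with a tangential control on a patch. These theorems give a strong solution which reaches rest exactly, but the control is computed from the initial datum, and continuity only extends its effect to a small neighborhood of that datum. A control common to a large ball must in addition contract the differences between solutions. We obtain this contraction by showing that the fluid can be made to behave as if its viscosity were arbitrarily large.

The proof starts from the equation with large viscosity and replaces it successively by equations which are closer to \eqref{eq:NS}. The viscosity is replaced by a drift $b$, entering through the vortex force $\curl u\times b$ and made of fine shears. This drift is replaced by oscillating potential flows, of which it is the Stokes drift. A potential flow is determined by boundary data, and two kinds of boundary layers make these data tangential and move them to $\Gamma_0$. Each of these limits is critical for the scaling of the equation. We therefore cut it into many small steps, taken at widely separated scales. The admissible size of a step does not depend on the previous ones, so that finitely many steps suffice.

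The main difficulty is to control strong solutions, up to the wall, during the creation of viscosity. The vortex force of a shear of amplitude and frequency $N$ is not bounded in the energy norm, and the no-slip condition gives no boundary condition for the vorticity. We couple the velocity with a corrected vorticity, weighted by the distance to the wall. For this pair, the shear is a small perturbation in the sense of maximal regularity (Proposition~\ref{prop:shear}).

Several ingredients come from earlier work. Successive enlargement of the class of controls is the method of Agrachev and Sarychev~\cite{AS}, and repeated homogenization is used for scalar diffusion by Armstrong and Vicol~\cite{AV}. The vortex force is that of Craik and Leibovich~\cite{CL}. Its realization by potential flows, with the harmonic exponentials of Calder\'on~\cite{Calderon}, is used in~\cite{HLZ}. To average these flows, we use correctors~\cite{PSV} regularized by the Stokes resolvent, a variant of the modified correctors of Debussche, Hug and M\'emin~\cite{DHM}. Boundary layers are absorbed by Hardy's inequality, as for Hopf's extension~\cite{Hopf}. The use of Rayleigh's streaming~\cite{Rayleigh} to cancel a slip, together with Runge approximation and a splitting over many frequencies, is due to~\cite{LLWZ}, and Sections~\ref{sec:standing}--\ref{sec:density} adapt it to our setting. Tangential waves are used to produce a normal flux in~\cite{HLZZ}, through a cubic interaction; we use a quadratic one, and need a flux of arbitrary size.

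Section~\ref{sec:setting} contains the setting and the main result, and Section~\ref{sec:criterion} a criterion for passing from one equation to another. The viscosity is created in Section~\ref{sec:shear} and the drift in Section~\ref{sec:average}. Boundary layers are constructed in Section~\ref{sec:layers}, and the proof is assembled in Section~\ref{sec:proof}.

Constants $C$ depend only on $\Omega$ and, where it appears, on the upper bound $\Lambda$ of the viscosities. Constants $C'$ may depend on everything except the parameter $N$ or $\eps$ of the limit under study.

\section{Functional setting and main result}\label{sec:setting}

\subsection{Spaces and auxiliary equations}

Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\Omega;\R^3)$, let $H$ and $V$ be its closures in $L^2$ and $H^1$, and let $A$ be the Stokes operator. We write $|\cdot|_p$ for the $L^p$ norm, $|\cdot|=|\cdot|_2$ and $\|v\|=|\nabla v|$. The element of $V'$ defined by a field $f$ is denoted by $Pf$. We fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance to $\Gamma$ in a collar $\{d<d_0\}$. We also fix $T,R>0$ and set $\K=\{u_0\in V:\|u_0\|\le R\}$. A function of $(t,x)$ is called \emph{admissible} if it is smooth up to the boundary and vanishes for $t$ near $0$ and $T$.

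A \emph{configuration} is a triple $\cc=(\nu,b,g)$, where $\nu\in C^\infty([0,T];[1,\infty)^3)$, $b$ is an admissible divergence-free field on $\overline\Omega$, and $g$ is an admissible field on $\Gamma$ with zero total flux. Its equation is
\begin{equation}\label{eq:conf}
 \partial_tu+\curl u\times(u+b)+\nabla p=\Delta_\nu u,\qquad\dv u=0,\qquad u|_\Gamma=g,
\end{equation}
with $\Delta_\nu=\sum_i\nu_i(t)\partial_i^2$. A scalar $\nu$ stands for $(\nu,\nu,\nu)$, so that \eqref{eq:NS} corresponds to $(1,0,g)$. By solving the stationary Stokes problem, $g$ has an admissible divergence-free lifting, which depends continuously on $g$ in $C^\infty$. If $G$ is any such lifting, $v=u-G$ satisfies
\begin{equation}\label{eq:v}
 \partial_tv+A_\nu v+\mathcal Lv+B(v)=f,\qquad v(0)=u_0,
\end{equation}
where $A_\nu=-P\Delta_\nu$, $B(v)=P\dv(v\otimes v)$, and
\[
 \mathcal Lv=P[\curl v\times b+\dv(G\otimes v+v\otimes G)],\qquad f=-P[\partial_tG-\Delta_\nu G+\curl G\times(G+b)].
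\]
The operator $\mathcal L$ is bounded from $H$ to $V'$, and $\|B(v)\|_{V'}\le|v|_4^2$. The equation \emph{stopped at $T'$} is \eqref{eq:v} with $\one_{t<T'}B(v)$ in place of $B(v)$. A solution is \emph{strong} if it is continuous in $H^1$ and square integrable in $H^2$. We rely on the following classical facts.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} For $v\in H^1_0$, $|v/d|\le C\|v\|$ and $|v|_4\le C|v|^{1/4}\|v\|^{3/4}$.
\item\label{C2} The space $\EE=L^{10}(0,T;V)\cap W^{1,10}(0,T;V')$ is compactly embedded in $C([0,T];D(A^s))$ for $s<2/5$, see~\cite{Amann}. Moreover $D(A^{3/8})\subset L^4$.
\item\label{C3} A positive self-adjoint operator $\mathsf A$ on a Hilbert space has maximal $L^{10}$ regularity~\cite{deSimon}: if $y'+\mathsf Ay=f$ and $y(0)=0$, then $\|y'\|_{L^{10}}+\|\mathsf Ay\|_{L^{10}}\le C\|f\|_{L^{10}}$, with an absolute constant.
\item\label{C4} For $u_0\in V$, equation \eqref{eq:v}, stopped or not, has a maximal strong solution, which is unique also among solutions in $\EE$. It can be continued as long as $|v|_4$ is bounded, and its strong norm is controlled by $\|u_0\|$, this bound and the coefficients. This is the usual theory~\cite{Temam}, since $D(A_\nu)=V\cap H^2$ by~\cite{GM}.
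\item\label{C5} Strong solutions of \eqref{eq:NS} with smooth $g$ are smooth for $t>0$. If $g=0$ and $|u_0|_4$ is small enough, they are global~\cite{GiMi}.
\end{enumerate}

\begin{remark}\label{rem:potential}
Let $h$ be admissible and harmonic in $x$. Then $u$ solves the equation of $(1,\nabla h,g)$ if and only if $u+\nabla h$ solves that of $(1,0,g+\nabla h|_\Gamma)$. The two solutions agree at times $0$ and $T$, and we identify these configurations.
\end{remark}

\subsection{Main result}

A wall velocity is extended by zero for $t\ge T$.

\begin{theorem}\label{thm:main}
Let $\Gamma_0\subset\Gamma$ be an open set which meets every component of $\Gamma$, and let $T,R,\rho>0$. Denote by $\mathcal T$ the space of $g\in C_c^\infty((0,T)\times\Gamma_0;\R^3)$ with $g\cdot n=0$.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Eddy viscosity.)} Let $\bar\nu=1+\vartheta^2$ with $\vartheta\in C_c^\infty(0,T)$. Assume that, for every $u_0\in\K$, the no-slip Navier--Stokes equations with viscosity $\bar\nu(t)$ have a strong solution $\bar u$ on $[0,T]$. Then there is $g\in\mathcal T$ such that, for every $u_0\in\K$, \eqref{eq:NS} has a strong solution on $[0,T]$, and $|u(T)-\bar u(T)|_4\le\rho$.
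\item \emph{(Absence of blow-up.)} There is $g\in\mathcal T$ such that, for every $u_0\in\K$, \eqref{eq:NS} has a strong solution on $[0,\infty)$, smooth on $(0,\infty)\times\overline\Omega$, and $|u(T)|_4\le\rho$.
\item \emph{(Boundary noise.)} For every $\delta>0$ there are $g_1,\dots,g_M\in\mathcal T$ such that, if $\xi_1,\dots,\xi_M$ are independent standard Gaussian variables, $g=\sum_j\xi_jg_j$ has the property stated in (ii) with probability at least $1-\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
In (iii), the exceptional event is the same for all $u_0\in\K$. The noise is smooth in time; we do not treat white noise. The fields $g$ and $g_j$ depend on $R$, they are large and highly oscillating, and the proof gives no useful bound on them. The assumption that $\Gamma_0$ meets every component of $\Gamma$ is used only in Lemma~\ref{lem:density}.
\end{remark}

\section{Approximation of one equation by another}\label{sec:criterion}

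We first give the estimate on which all the limits rest. Let $\mathbb V$ be either $V$ or $V\times H^1_0(\Omega;\R^3)$. On $H^1_0$, $A_\nu$ means $-\Delta_\nu$.

\begin{lemma}\label{lem:linear}
For every $\Lambda\ge1$ there is $\kappa>0$, depending only on $\Omega$ and $\Lambda$, with the following property. Let $1\le\nu_i\le\Lambda$, and let $y\in L^2(t_0,T;\mathbb V)\cap H^1(t_0,T;\mathbb V')$ satisfy $\|y(t_0)\|\le C_0$ and
\[
 \|\partial_ty+A_\nu y\|_{\mathbb V'}\le\kappa\|y\|+C_0(1+|y|)\qquad\text{for a.e. }t .
\]
Then the norm of $y$ in $L^{10}(t_0,T;\mathbb V)\cap W^{1,10}(t_0,T;\mathbb V')$ is bounded in terms of $C_0$, $\nu$ and $T$.
\end{lemma}

\begin{proof}
If $\kappa\le1/2$, the energy estimate bounds $\sup_t|y|$. We may thus write $\partial_ty+A_\nu y=\mathcal B(t)y+f$, where $f$ is bounded in $L^\infty(\mathbb V')$ and $\mathcal B(t):\mathbb V\to\mathbb V'$ is an operator of rank at most one and of norm at most $\kappa$.

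For fixed $s$, $A_\nu(s)$ is positive and self-adjoint on $\mathbb V'$, with domain $\mathbb V$, for a scalar product equivalent to the usual one with constants depending on $\Lambda$. By \ref{C3}, the inverse of $\partial_t+A_\nu(s)$ maps $L^{10}(\mathbb V')$ to $L^{10}(\mathbb V)$, on any interval, with norm at most $C_\Lambda$. Take $\kappa=\min(1/2,1/(4C_\Lambda))$, and cut $[t_0,T]$ into intervals on which $A_\nu$ varies by at most $\kappa$ in $\mathcal L(\mathbb V,\mathbb V')$. On these intervals successively, a Neumann series gives a solution of the linear equation with the required bound. It coincides with $y$ by the energy estimate.
\end{proof}

\begin{definition}
A configuration $\cc$ is \emph{regular} if its equation has a strong solution on $[0,T]$ for every $u_0\in\K$. We then set $\mathsf S_\cc u_0=u(T)$. For a regular $\cc$, we write $\cc_k\to\cc$ if $\cc_k$ is regular for large $k$ and
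\[
 \sup_{u_0\in\K}|\mathsf S_{\cc_k}u_0-\mathsf S_\cc u_0|_4\longrightarrow0 .
\]
We say that $\cc$ \emph{can be replaced} by configurations of a given class if $\cc_k\to\cc$ for some sequence in this class.
\end{definition}

By the triangle inequality, finitely many replacements may be performed one after the other.

\begin{lemma}[Convergence criterion]\label{lem:criterion}
Let $\cc$ be regular and let $\cc_k$ be configurations, with given liftings. Assume the following, along every subsequence. If $v_k$ are strong solutions on $[0,T]$ of the equations \eqref{eq:v} of $\cc_k$ stopped at $T_k\to T_*$, with
\[
 v_k(0)\in\K,\qquad\sup_k\sup_{t\le T_k}|v_k(t)|_4<\infty,
\]
then a further subsequence converges in $C([0,T];L^4)$ to a solution in $\EE$ of the equation of $\cc$ stopped at $T_*$. Then $\cc_k\to\cc$.
\end{lemma}

\begin{proof}
Let $u_{0,k}\in\K$. After extraction, $u_{0,k}\to u_0\in\K$ in $L^4$. Let $v$ be the solution of \eqref{eq:v} for $\cc$ and $u_0$, and let $M=1+\sup_t|v|_4$. Let $T_k$ be the first time at which the solution $v_k$ for $\cc_k$ and $u_{0,k}$ has $L^4$ norm $M$, with $T_k=T$ if there is none. By \ref{C4}, $v_k$ exists up to $T_k$, and we continue it by the stopped equation.

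Along a subsequence, $T_k\to T_*$ and $v_k$ converges in $C([0,T];L^4)$. By uniqueness, the limit is $v$ on $[0,T_*]$. Hence $|v_k(T_k)|_4\to|v(T_*)|_4<M$, so that $T_k=T$ for large $k$, and $\mathsf S_{\cc_k}u_{0,k}\to\mathsf S_\cc u_0$.

The constant sequence $\cc_k=\cc$ satisfies the assumption, by Lemma~\ref{lem:linear} and \ref{C2}. Thus also $\mathsf S_\cc u_{0,k}\to\mathsf S_\cc u_0$. Since the data $u_{0,k}$ and the subsequence are arbitrary, the lemma follows.
\end{proof}

\section{Enhanced viscosity from a shear drift}\label{sec:shear}

\subsection{Formal computation}

Let $a\in C_c^\infty(0,T)$. We set
\[
 F=a(t)\sin(Nx_3),\qquad b_N=F'e_1,\qquad\gamma=F/\nu_3,
\]
where, in this section, a prime on a function denotes $\partial_3$. With $\omega=\curl v$, the vortex force is $F'\omega\times e_1=F'(0,\omega_3,-\omega_2)$. It only involves $\omega_2$ and $\omega_3$, which are advected by $b_N$ but not stretched. The usual Taylor dispersion then suggests that $F'\omega_j$ converges to $-\nu_*\partial_1\omega_j$, where
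\[
 \nu_*=\frac{a^2}{2\nu_3}.
\]
The component $\omega_1$ is stretched by the term $F''\omega_3$, of order $N^2$. We remove this term by adding the corrector $\gamma\omega_3$ to $\omega_1$.

\subsection{The limit}

\begin{proposition}\label{prop:shear}
There is $a_0>0$, depending only on $\Omega$ and $\Lambda$, with the following property. If $1\le\nu_i\le\Lambda$, $|a|\le a_0$ and $\cc=(\nu+(\nu_*,0,0),b,0)$ is regular, then $(\nu,b+b_N,0)\to\cc$ as $N\to\infty$.
\end{proposition}

\begin{proof}
We take $a_0\le1$ and apply Lemma~\ref{lem:criterion}, with zero liftings. Let $v=v_N$ be stopped solutions as in that lemma. Set $U=b+\one_{t<T_N}v$, which is bounded in $L^\infty(0,T;L^4)$, and $E=\omega\times U$. With $\mathcal D=\partial_t-\Delta_\nu+F'\partial_1$, we have
\begin{equation}\label{eq:shear}
 \partial_tv+A_\nu v+P(F'\omega\times e_1)=-PE,\qquad\mathcal D\omega=F''\omega_3e_1-\curl E .
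\end{equation}

\emph{Corrected vorticity.} Let $\widetilde\omega=\omega+\gamma\omega_3e_1$. We compute
\[
 \mathcal D(\gamma\omega_3)=\gamma\mathcal D\omega_3+(\partial_t\gamma)\omega_3-F''\omega_3-2F'\partial_3\omega_3 .
\]
Since $\dv\omega=0$, we have $-\partial_3\omega_3=\partial_1\widetilde\omega_1+\partial_2\widetilde\omega_2-\gamma\partial_1\widetilde\omega_3$. Therefore
\begin{equation}\label{eq:tilde}
 \partial_t\widetilde\omega-\Delta_\nu\widetilde\omega+\sum_{j=1,2}M_j'\partial_j\widetilde\omega=(\partial_t\gamma)\omega_3e_1-\curl E-[\partial_1(\gamma E_2)-\partial_2(\gamma E_1)]e_1,
\end{equation}
where the matrices $M_j(t,x_3)$ are defined by
\[
 M_1\xi=F\xi-2F\xi_1e_1+\nu_3^{-1}F^2\xi_3e_1,\qquad M_2\xi=-2F\xi_2e_1 .
\]
They are bounded by $Ca_0$, and for $j=1,2$,
\begin{equation}\label{eq:null}
 M_j'\partial_j\widetilde\omega=\partial_3(M_j\partial_j\widetilde\omega)-\partial_j(M_j\partial_3\widetilde\omega).
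\end{equation}

\emph{Uniform bounds.} Let $\zeta=d\,\widetilde\omega$. Since $v$ is strong, $\zeta\in L^2(H^1_0)\cap H^1(H^{-1})$. Moreover
\[
 |\widetilde\omega|\le2\|v\|,\qquad|d\nabla\widetilde\omega|\le\|\zeta\|+C\|v\|,\qquad|d\,\omega|_4\le2|\zeta|_4 .
\]
We test \eqref{eq:tilde} with $d\,\psi$, where $\psi\in H^1_0$, and note that $|d^{-1}\nabla(d\,\psi)|\le C\|\psi\|$ by \ref{C1}. By \eqref{eq:null}, the terms containing $M_j$ contribute at most $Ca_0(\|\zeta\|+\|v\|)\|\psi\|$. The commutator of $d$ with $\Delta_\nu$ contributes at most $C\|v\|\|\psi\|$. The right-hand side contributes at most $C'(|\zeta|+|d\,E|)\|\psi\|$, and $|d\,E|\le C'|\zeta|_4$. Using \ref{C1} and Young's inequality, we obtain
\begin{equation}\label{eq:zeta}
 \|\partial_t\zeta-\Delta_\nu\zeta\|_{H^{-1}}\le Ca_0\|\zeta\|+C\|v\|+C'|\zeta| .
\end{equation}
For $\psi\in V$, since $\omega_j=\widetilde\omega_j$ for $j=2,3$,
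\[
 |(F'\omega\times e_1,\psi)|=\Big|\int_\Omega F\,\partial_3(\omega_3\psi_2-\omega_2\psi_3)\Big|\le Ca_0\big(\|v\|\|\psi\|+|d\nabla\widetilde\omega||\psi/d|\big).
\]
Also $\|PE\|_{V'}\le C'(1+|v|)$. Hence
\begin{equation}\label{eq:vel}
 \|\partial_tv+A_\nu v\|_{V'}\le Ca_0(\|v\|+\|\zeta\|)+C'(1+|v|).
\end{equation}
By \eqref{eq:zeta} and \eqref{eq:vel}, the pair $y=(v,a_0^{1/2}\zeta)$ satisfies the inequality of Lemma~\ref{lem:linear} as soon as $Ca_0^{1/2}\le\kappa$. This fixes $a_0$.

It remains to choose the initial time. We have $a=0$ on some interval $[0,t_1]$. On this interval, \ref{C4} bounds $v$ in the strong norm and in the norm of $\EE$, uniformly in $N$. We apply Lemma~\ref{lem:linear} from a time $t_0\in(0,t_1)$, depending on $N$, at which $v$ is bounded in $H^2$. It follows that $v$ is bounded in $\EE$ and that $\zeta$ is bounded in $L^2(H^1_0)\cap H^1(H^{-1})$.

\emph{Identification of the limit.} Along a subsequence, $v$ converges in $C([0,T];L^4)$ and weakly in $\EE$. By the Aubin--Lions lemma applied to $\zeta$, the components $\omega_2,\omega_3$ converge strongly in $L^2(0,T;L^2_{\rm loc})$. Hence $E_1=\omega_2U_3-\omega_3U_2$ converges strongly in $L^1_{\rm loc}$.

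Let $\chi_N=a\cos(Nx_3)/(N\nu_3)$, so that $\chi_N'=-\gamma$ and $-\nu_3\chi_N''=F'$. We test the equation for $\omega_j$, $j=2,3$, with $\chi_N\phi$, where $\phi\in C_c^\infty((0,T)\times\Omega)$. This gives
\[
 \iint\omega_j\big(F'\phi+2F\partial_3\phi-F'\chi_N\partial_1\phi\big)=-\delta_{j2}\iint\gamma E_1\phi+O(N^{-1}).
\]
In the weak-$*$ topology of $L^\infty$, $F$ and $\gamma$ tend to $0$ and $F'\chi_N$ tends to $\nu_*$. Denoting the limits again by $v$ and $\omega$, we deduce that, in the sense of distributions, the vortex force converges to
\[
 -\nu_*\partial_1(\omega\times e_1)=-\nu_*\partial_1^2v+\nabla(\nu_*\partial_1v_1).
\]
The other terms of the first equation in \eqref{eq:shear} pass to the limit directly. We obtain the stopped equation of $\cc$.
\end{proof}

\begin{corollary}\label{cor:shear}
Let $\bar\nu=1+\vartheta^2$ with $\vartheta\in C_c^\infty(0,T)$. If $(\bar\nu,0,0)$ is regular, it can be replaced by configurations $(1,b,0)$, where $b$ is a finite sum of fields $a(t)\cos(Nx_j)e_i$ with $i\ne j$ and $a\in C_c^\infty(0,T)$.
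\end{corollary}

\begin{proof}
Let $\Lambda=\max\bar\nu$ and let $M$ be an integer with $2\Lambda^2/M\le a_0^2$. Proposition~\ref{prop:shear} with $a=\vartheta(2\nu_3/M)^{1/2}$ lowers $\nu_1$ by $\vartheta^2/M$ and adds one shear to the drift. We apply it $M$ times, and do the same for $\nu_2$ and $\nu_3$ after a cyclic permutation of the coordinates.
\end{proof}

\section{Oscillating drifts and modified correctors}\label{sec:average}

\subsection{Formal construction of the corrector}

From now on $\nu=1$. For a smooth divergence-free field $X$, let $B_Xv=P(\curl v\times X)$. Its adjoint is
\[
 B_X^*\psi=\curl(X\times\psi)=-[X,\psi],\qquad\text{where }[X,Y]=(X\cdot\nabla)Y-(Y\cdot\nabla)X .
\]
Thus $B_X$ maps $V$ to $H$ and $H$ to $V'$, with norm at most $C\|X\|_{C^1}$, and $B_X^*$ preserves $\mathcal V$.

Consider a drift $\eps^{-1}Z$, with $Z=X\cos\theta+Y\sin\theta$ and $\theta=t/\eps^2$, and let $\widetilde Z=X\sin\theta-Y\cos\theta$. The singular term $\eps^{-1}B_Zv$ is formally removed by adding $\eps B_{\widetilde Z}v$ to $v$. But this corrector loses a derivative and does not vanish on the wall. As in~\cite{DHM}, we restore the boundary condition with the Stokes resolvent at the time scale $\eps^2$. We put the resolvent on both sides, so that the corrector is bounded both on $V$ and on $V'$.

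\subsection{The averaging result}

The next statement also allows for a boundary layer $w_\eps$, which will be needed in Section~\ref{sec:layers}.

\begin{proposition}\label{prop:average}
There is $\eta>0$, depending only on $\Omega$, with the following property. Let $X,Y,X_\eps,Y_\eps,w_\eps$ be admissible divergence-free fields, with $X_\eps\to X$ and $Y_\eps\to Y$ in $C^\infty$. Let $\cc=(1,b+\frac12[X,Y],g)$ be regular and let $G$ be a lifting of $g$. Set
\begin{gather*}
 b_\eps=\eps^{-1}\big(X_\eps\cos(t/\eps^2)+Y_\eps\sin(t/\eps^2)\big),\\
 r_\eps=P\big[\partial_tw_\eps-\Delta w_\eps+\dv(w_\eps\otimes w_\eps+G\otimes w_\eps+w_\eps\otimes G)+\curl w_\eps\times(b+b_\eps)\big].
\end{gather*}
Assume that:
\begin{enumerate}[label=(\alph*)]
\item $\|X(t)\|_{C^1}$, $\|Y(t)\|_{C^1}$ and $|d\,w_\eps(t)|_\infty$ are at most $\eta$, for all $t$ and small $\eps$;
\item $w_\eps$ and $\curl w_\eps\times b_\eps$ tend to $0$ uniformly on compact subsets of $[0,T]\times\Omega$;
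\item $r_\eps$ is bounded in $L^\infty(0,T;V')$.
\end{enumerate}
Then $(1,b+b_\eps,g+w_\eps|_\Gamma)\to\cc$ as $\eps\to0$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:criterion} with the liftings $G+w_\eps$. Define $Z$ and $\widetilde Z$ as above, from $X_\eps$ and $Y_\eps$. Let $\mathcal L$ and $f$ be as in \eqref{eq:v} for $(1,b,g)$. The stopped solutions $v=v_\eps$ satisfy
\[
 \partial_tv=-\eps^{-1}B_Z(v+G)-Av+\mathsf h,
\]
where
\[
 \mathsf h=f-r_\eps-\mathcal Lv-\one_{t<T_\eps}B(v)-P\dv(w_\eps\otimes v+v\otimes w_\eps).
\]
By (a), (c) and Hardy's inequality, $\|\mathsf h\|_{V'}\le C\eta\|v\|+C'(1+|v|)$.

\emph{Change of unknown.} Let $J=(I+\eps^2A)^{-1}$, which is a contraction on $V$, $H$ and $V'$. By the spectral theorem, $\eps J$ has norm at most $1$ from $V'$ to $H$ and from $H$ to $V$. Likewise, $\eps^{-1}(I-J)$ has norm at most $1$ from $V$ to $H$ and from $H$ to $V'$. Set
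\[
 K=\eps JB_{\widetilde Z}J,\qquad k=\eps JB_{\widetilde Z}G,\qquad y=v+Kv+k .
\]
The norm of $K$ is at most $C\eta$ on $V$ and on $V'$, hence on $D(A^s)$ for $|s|\le1/2$. We take $\eta$ so small that this is at most $1/2$. The norm of $K$ from $H$ to $V'$ is $O(\eps)$. Also $\|k\|\le C'$ and $|k|\le C'\eps$. Since $\partial_\theta\widetilde Z=Z$,
\begin{equation}\label{eq:y}
\begin{aligned}
 \partial_ty={}&(I+K)(\mathsf h-Av)-JB_{\widetilde Z}JB_Z(v+G)\\
 &+\eps^{-1}(JB_ZJ-B_Z)v+\eps^{-1}(J-I)B_ZG+e_\eps .
\end{aligned}
\end{equation}
Here $e_\eps$ collects the time derivatives of $X_\eps$, $Y_\eps$ and $G$, and $\|e_\eps\|_{V'}\le C'\eps(1+|v|)$.

\emph{Uniform bounds.} We write $JB_ZJ-B_Z=(J-I)B_Z+JB_Z(J-I)$ and $Ay=Av+AKv+Ak$. The above operator bounds give
\[
 \|\partial_ty+Ay\|_{V'}\le C\eta\|v\|+C'(1+|v|)\le2C\eta\|y\|+C'(1+|y|).
\]
For $\eta$ small, Lemma~\ref{lem:linear} shows that $y$ is bounded in $\EE$. Fix $s\in(3/8,2/5)$. Then $v=(I+K)^{-1}(y-k)$ is bounded in $L^{10}(V)$ and in $C([0,T];D(A^s))$, and $v-y\to0$ in $C([0,T];V')$. By \ref{C2} and interpolation, $v$ and $y$ converge in $C([0,T];L^4)$, along a subsequence, to the same element of $\EE$.

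\emph{Identification of the limit.} We test \eqref{eq:y} with $\psi\in\mathcal V$. Both $\psi$ and $B_Z^*\psi$ are bounded in $D(A^2)$. Therefore $J\psi-\psi=O(\eps^2)$ in $V$, and $JB_Z^*J\psi-B_Z^*\psi$ is $O(\eps^2)$ in $H$ and $O(\eps)$ in $V$. The same holds for $\widetilde Z$, so that $K^*\psi=O(\eps)$ in $V$. Consequently, the term containing $K$ and the whole second line of \eqref{eq:y} tend to zero. By (b), so do the terms of $\mathsf h$ which contain $w_\eps$, including $r_\eps$.

Up to a vanishing error, the remaining oscillating term is $-(v+G,B_Z^*B_{\widetilde Z}^*\psi)$. The average of $B_Z^*B_{\widetilde Z}^*\psi$ over $\theta$ converges to
\[
 \tfrac12\big([Y,[X,\psi]]-[X,[Y,\psi]]\big)=\tfrac12B_{[X,Y]}^*\psi .
\]
Since $v$ converges in $C([0,T];H)$, this term converges to $-\frac12(B_{[X,Y]}(v+G),\psi)$. We obtain the stopped equation of $\cc$.
\end{proof}

\begin{corollary}\label{cor:average}
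\begin{enumerate}[label=(\roman*)]
\item If $(1,0,g)$ is regular and $g_k\to g$ in $C^\infty$, then $(1,0,g_k)\to(1,0,g)$.
\item Let $b$ be as in Corollary~\ref{cor:shear}. If $(1,b,0)$ is regular, it can be replaced by configurations $(1,0,\nabla h|_\Gamma)$, where $h$ is admissible and harmonic in the whole of $\R^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take zero drifts, and let $w$ be the Stokes lifting of $g_k-g$.

For (ii), let $h_\pm=\exp(N(\pm x_1+ix_3)/2)$. These functions are harmonic, and $[\nabla h_+,\nabla h_-]=\frac12N^3e^{iNx_3}e_1$. Taking the real part,
\[
 \tfrac12N^3\cos(Nx_3)e_1=[\nabla\Re h_+,\nabla\Re h_-]-[\nabla\Im h_+,\nabla\Im h_-].
\]
Write each time coefficient $a$ of $b$ as $a\widetilde a$, with $\widetilde a\in C_c^\infty(0,T)$ equal to one on its support. Then $b$ is a finite sum of terms $\frac12[X,Y]$, where $X$ and $Y$ are gradients of admissible entire harmonic functions. Replacing each pair by $M$ copies of $M^{-1/2}(X,Y)$, we may assume that (a) holds. We remove these terms one by one by Proposition~\ref{prop:average}, with $w_\eps=0$. Each step adds a harmonic gradient to the drift, and we conclude by Remark~\ref{rem:potential}.
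\end{proof}

\section{Boundary layers}\label{sec:layers}

\subsection{Profiles}

Functions on $\Gamma$ are extended to the collar so as to be constant along normals; in particular $n=\nabla d$. Let $\varphi$ be smooth on an open set $O\subset\Gamma$ and let $\tau=\nabla_\Gamma\varphi$. In the collar over $O$, $\nabla\varphi=\tau+d\,\varrho$ with $\varrho$ smooth. The fast variables are
\[
 \theta=\lambda t/\eps^2+\varphi(x)/\eps,\qquad z=d(x)/\eps .
\]
A \emph{profile} is a smooth function $\Phi(t,x,\theta,z)$, $2\pi$-periodic in $\theta$, which decays exponentially as $z\to\infty$ together with all its derivatives. In $(t,x)$, it is compactly supported in $(0,T)$ times the collar over $O$, wall included. We write $\Phi^\eps$ for its value at the fast variables and $\langle\Phi\rangle$ for its mean in $\theta$. A profile given only for $x\in\Gamma$ is extended along normals and multiplied by a fixed cut-off $\chi(d)$, equal to one near $d=0$. We have
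\[
 \nabla\Phi^\eps=(\eps^{-1}D\Phi+D_1\Phi)^\eps,\qquad D=\tau\partial_\theta+n\partial_z,\qquad D_1=\nabla_x+z\varrho\,\partial_\theta .
\]
The leading part of $\partial_t-\Delta$ is $\eps^{-2}L$, where $L=\lambda\partial_\theta-\Delta_0$ and $\Delta_0=D\cdot D$.

Three observations will be used repeatedly. First, $|d\,\Phi^\eps|\le C'\eps^{3/2}$, so that $\eps^{-3/2}P\Phi^\eps$ is bounded in $L^\infty(V')$ by Hardy's inequality. We call such terms, and terms bounded in $L^\infty$, \emph{negligible}: they are compatible with condition (c). Second, if $\Phi$ vanishes for $x\in\Gamma$, then $\Phi^\eps=\eps\widetilde\Phi^\eps$ for another profile $\widetilde\Phi$. Thus the terms of order $\eps^{-2}$ only need to be canceled for $x\in\Gamma$. Third, for any smooth field $\Psi$,
\begin{equation}\label{eq:trace}
 n\cdot\curl\Psi=\dv_\Gamma(\Psi\times n)\qquad\text{on }\Gamma .
\end{equation}

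\subsection{Traveling waves and impermeability}\label{sec:travel}

Here we assume that $|\tau|=1$, and we choose $\lambda=15/8$ to simplify the constants. Let $\beta=\tau\times n$, so that $D\times(\psi\beta)=\psi_z\tau-\psi_\theta n$. Write $\{\psi,\omega\}=\psi_z\omega_\theta-\psi_\theta\omega_z$. The field $W=D\times(\psi\beta)$ solves
\begin{equation}\label{eq:cellW}
 LW+(W\cdot D)W+D\Pi=0
\end{equation}
for some decaying $\Pi$ as soon as
\begin{equation}\label{eq:cell}
 L\Delta_0\psi+\{\psi,\Delta_0\psi\}=0 .
\end{equation}
Indeed, a decaying field $E_1\tau+E_2n$ with $\partial_zE_1=\partial_\theta E_2$ is equal to $-D\int_z^\infty E_2$.

For $c\in\{\frac14,\frac12\}$, let $\mathsf X^s_c$ be the space of functions $f(\theta,z)$ with $e^{cz}f\in H^s(\mathbb T\times\R_+)$. The operators $L$ and $\Delta_0$ have right inverses $L^{-1}$ and $\Delta_0^{-1}$, bounded from $\mathsf X^s_c$ to $\mathsf X^{s+2}_c$, whose values are independent of $\theta$ at $z=0$. On functions of zero mean, we solve the Dirichlet problem, which is coercive for the weighted unknown because $c<1$. On functions of $z$ alone, we integrate twice from infinity.

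\begin{lemma}[Cell problem]\label{lem:cell}
For small $|a|$, there is a solution $\psi_a$ of \eqref{eq:cell}, smooth in $a$ with values in every $\mathsf X^s_{1/2}$, such that $\psi_0=0$ and $\psi_a(\theta,0)=a^2$.
\end{lemma}

\begin{proof}
Let $\mu=(5+3i)/4$, so that $\mu^2=1+i\lambda$. Set $q(z)=e^{-\mu z}-e^{-z}$ and $\psi^{(1)}=\Re(qe^{i\theta})$. Then $L\Delta_0\psi^{(1)}=0$ and $\psi^{(1)}(\theta,0)=0$. We solve
\[
 \psi=\alpha\psi^{(1)}-\Delta_0^{-1}L^{-1}\{\psi,\Delta_0\psi\}.
\]
The quadratic map is bounded from $\mathsf X^s_{1/2}$ to $\mathsf X^{s+1}_{1/2}$ for $s\ge4$. The implicit function theorem in $\mathsf X^4_{1/2}$, followed by induction on $s$, gives a solution which is smooth in $\alpha$ near $0$, with values in all these spaces. It has the form $\alpha\psi^{(1)}+\alpha^2\psi^{(2)}+O(\alpha^3)$, and its value at $z=0$ does not depend on $\theta$.

Since $\langle\{\psi,\Delta_0\psi\}\rangle=-\partial_z^2\langle\psi_z\psi_\theta\rangle$, the mean of \eqref{eq:cell} gives
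\[
 \langle\psi^{(2)}\rangle_{zz}=-\tfrac12\Im(q_z\bar q),\qquad\Im(q_z\bar q)=-\tfrac34e^{-5z/2}+\Im\big((\mu-1)e^{-(1+\mu)z}\big).
\]
The integrals of $\Im(q_z\bar q)$ against $1$ and $z$ are $-\frac3{10}+\frac4{15}=-\frac1{30}$ and $-\frac3{25}+\frac2{25}=-\frac1{25}$. Hence
\begin{equation}\label{eq:moments}
 \langle\psi^{(2)}\rangle(0)=\tfrac1{50},\qquad\langle\psi^{(2)}\rangle_z(0)=-\tfrac1{60}.
\end{equation}
Thus $\psi|_{z=0}=\alpha^2Q(\alpha)$, with $Q$ smooth and $Q(0)>0$. We take $a=\alpha\sqrt{Q(\alpha)}$ as the new parameter.
\end{proof}

The value $a^2$ measures the flux carried along the wall by the layer. Its variations act on the outer flow as blowing or suction.

\begin{proposition}\label{prop:flux}
There is $a_1>0$, depending only on $\Omega$, with the following property. Let $(1,0,g)$ be regular and let $a\in C_c^\infty((0,T)\times O)$ with $|a|\le a_1$. Then there are $g_\eps$, equal to $g$ outside the support of $a$, such that $(1,0,g_\eps)\to(1,0,g)$ and
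\[
 g_\eps\cdot n=g\cdot n-\dv_\Gamma(a^2\tau).
\]
\end{proposition}

\begin{proof}
Let $\psi=\psi_{a(t,x)}$ and $\Psi_0=\psi\beta$. Let $W_0=D\times\Psi_0$, and let $\Pi_0$ be the pressure in \eqref{eq:cellW}. We look for
\[
 w_\eps=\curl(\Psi_0^\eps+\eps\Psi_1^\eps-\eps\Xi),
\]
where $\Psi_1$ is a profile and $\Xi(t,x)$ is smooth and independent of $\eps$. Put $W_1=D\times\Psi_1$.

\emph{Expansion of the residual.} We add $\nabla(\eps^{-2}\Pi_0+\eps^{-1}\Pi_1)^\eps$ inside the bracket defining $r_\eps$, with zero drifts. The coefficient of $\eps^{-3}$ vanishes near $\Gamma$ by \eqref{eq:cellW}. The coefficient of $\eps^{-2}$ is
\begin{equation}\label{eq:second}
 LW_1+(W_0\cdot D)W_1+(W_1\cdot D)W_0+D\Pi_1+\mathcal R,
\end{equation}
where $\mathcal R$ depends only on $\Psi_0$, $\Pi_0$ and $G$. For $x\in\Gamma$, $\mathcal R$ is smooth in $(t,x)$ with values in every $\mathsf X^s_{1/4}$, and it vanishes outside the support of $a$. All the other terms are negligible, including those which contain $\Xi$.

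\emph{Second profile.} Write $W_1=D\times(\widetilde\psi\beta)+\omega\beta$. For a suitable $\Pi_1$, the expression \eqref{eq:second} vanishes on $\Gamma$ if
\begin{align*}
 \omega&=-L^{-1}\big(\mathcal R\cdot\beta+\{\psi,\omega\}\big),\\
 \widetilde\psi&=\Delta_0^{-1}L^{-1}\big(\partial_\theta\mathcal R\cdot n-\partial_z\mathcal R\cdot\tau-\{\psi,\Delta_0\widetilde\psi\}-\{\widetilde\psi,\Delta_0\psi\}\big).
\end{align*}
For $a_1$ small, independently of $\mathcal R$, these linear equations are solved by Neumann series in $\mathsf X^2_{1/4}$ and $\mathsf X^4_{1/4}$. Each right-hand side gains one derivative, so that the solutions are profiles. We set
\[
 \Psi_1=\widetilde\psi\beta+\partial_\theta^{-1}(\omega-\langle\omega\rangle)\,n+\Big(\int_z^\infty\langle\omega\rangle\Big)\tau .
\]
Then $D\times\Psi_1=W_1$, and the tangential part of $\Psi_1$ at $z=0$ does not depend on $\theta$. Let $\Xi$ be this tangential part, multiplied by $\chi(d)$.

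\emph{Conclusion.} On $\Gamma$, the vector potential of $w_\eps$ has tangential part $a^2\beta$. Since $\beta\times n=-\tau$, \eqref{eq:trace} gives $w_\eps\cdot n=-\dv_\Gamma(a^2\tau)$. Moreover $|d\,w_\eps|_\infty\le\sup z|W_0|+C'\eps\le Ca_1+C'\eps$, and $w_\eps\to0$ away from the wall. For $a_1$ small, Proposition~\ref{prop:average} applies with zero drifts, and we take $g_\eps=g+w_\eps|_\Gamma$.
\end{proof}

A weaker wave produces a tangential velocity instead. This will be used for the Gaussian wall motion.

\begin{proposition}\label{prop:weak}
Let $a\in C_c^\infty((0,T)\times O)$ be of any size, and let
\[
 \mathsf g_\eps[a]=\eps^{-1/2}a\,\Re\big((1-\mu)e^{i\theta}\big)\tau .
\]
If $\cc=(1,0,g+\frac1{60}a^2\tau)$ is regular, then $(1,0,g+\mathsf g_\eps[a])\to\cc$.
\end{proposition}

\begin{proof}
The function $\psi^{(2)}$ only contains the Fourier modes $0$ and $\pm2$. Let $\mu_2^2=4+2i\lambda$ with $\Re\mu_2>0$. We add to $\psi^{(2)}$ a function $\Re(c\,e^{2i\theta}(e^{-\mu_2z}-e^{-2z}))$, which lies in the kernel of $L\Delta_0$ and vanishes at $z=0$. By \eqref{eq:moments}, we can choose $c$ so that $\psi^{(2)}=\frac1{50}$ and $\psi^{(2)}_z=-\frac1{60}$ at $z=0$, for all $\theta$. Set
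\[
 w_\eps=\curl\Big[\big(\eps^{1/2}a\psi^{(1)}\beta+\eps a^2\psi^{(2)}\beta\big)^\eps-\tfrac\eps{50}\chi(d)a^2\beta\Big].
\]
The bracket vanishes on $\Gamma$, so that the trace of $w_\eps$ is the cross product of $n$ with its normal derivative. This is $\mathsf g_\eps[a]-\frac1{60}a^2\tau$. In the residual, the terms of order $\eps^{-5/2}$ and $\eps^{-2}$ are canceled near $\Gamma$ by pressures, since
\[
 L\Delta_0\psi^{(1)}=0,\qquad L\Delta_0\psi^{(2)}+\{\psi^{(1)},\Delta_0\psi^{(1)}\}=0 .
\]
The other terms are negligible. Finally $|d\,w_\eps|_\infty\le C'\eps^{1/2}$, and Proposition~\ref{prop:average} applies.
\end{proof}

\begin{lemma}\label{lem:decomp}
Let $\Gamma'\subset\Gamma$ be open, and let $Q$ be a smooth tangent field with compact support in $(0,T)\times\Gamma'$. Then $Q$ is a finite sum $\sum_ja_j^2\nabla_\Gamma\varphi_j$, where $|\nabla_\Gamma\varphi_j|=1$ on an open set $O_j\subset\Gamma'$, $a_j\in C_c^\infty((0,T)\times O_j)$ and $|a_j|\le a_1$.
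\end{lemma}

\begin{proof}
Near any point, the geodesic distances to two suitable nearby points have unit and independent gradients. By a partition of unity, $Q$ is a sum of fields $f\nabla_\Gamma\varphi$ with $f$ compactly supported. If $\widetilde f$ is a cut-off equal to one on the support of $f$, then $4f=(\widetilde f+f)^2-(\widetilde f-f)^2$. The minus sign is absorbed by changing $\varphi$ into $-\varphi$. Finally, we replace each amplitude $a$ by $M$ copies of $M^{-1/2}a$.
\end{proof}

\subsection{Standing waves and the no-slip condition}\label{sec:standing}

We now take $O=\Gamma$, $\varphi=0$ and $\lambda=1$, so that $L=\partial_\theta-\partial_z^2$. Fix a small open disc $\Gamma_1\subset\Gamma$ with $\overline{\Gamma_1}\subset\Gamma_0$. Let $\mathcal H$ be the space of harmonic functions $h\in C^\infty(\overline\Omega)$ with $\partial_nh\in C_c^\infty(\Gamma_1)$. For a function $h$ on $\Gamma$, we define
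\begin{equation}\label{eq:slip}
 \sigma(h)=\tfrac14\nabla_UU+\tfrac12(\dv_\Gamma U)U,\qquad U=\nabla_\Gamma h,
\end{equation}
where $\nabla_U$ is the covariant derivative on $\Gamma$. Up to its sign, this is Rayleigh's slip velocity, see~\cite[(1.7)]{LLWZ}.

\begin{proposition}\label{prop:slip}
There is $\eta_1>0$, depending only on $\Omega$, with the following property. Let $(1,0,g)$ be regular, and let $h=\alpha(t)h_0(x)$, with $\alpha\in C_c^\infty(0,T)$, $h_0\in\mathcal H$ and $\sup_t\|\nabla h\|_{C^1}\le\eta_1$. Then there are $g_\eps$, equal to $g+\sigma(h)$ in a neighborhood of $\Gamma\setminus\Gamma_1$, such that $(1,0,g_\eps)\to(1,0,g)$.
\end{proposition}

\begin{proof}
Let $\chi_1:\Gamma\to[0,1]$ be smooth, equal to $0$ near the support of $\partial_nh_0$ and to $1$ near $\Gamma\setminus\Gamma_1$. Let $X=\nabla h$ and $U=\chi_1X|_\Gamma$, which is tangent. We set
\[
 s=e^{i\pi/4},\qquad\phi=-\Re e^{i\theta-sz},\qquad\mathcal I\Phi=\int_z^\infty\Phi,\qquad m(\theta)=\mathcal I\phi|_{z=0}=-\cos(\theta-\tfrac\pi4).
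\]
Let $h_1$ be harmonic in $\Omega$, of zero mean, with $\partial_nh_1=-\dv_\Gamma U$. The drift
\[
 b_\eps=\eps^{-1}X\cos\theta+m(\theta)\nabla h_1
\]
is a harmonic gradient. It has the form required in Proposition~\ref{prop:average}, with limits $X$ and $Y=0$.

\emph{The layer.} For a tangent profile $\widehat W$, supported over the support of $\chi_1$, let
\[
 w^0=\curl\big(n\times\mathcal I(\phi U+\eps\widehat W)\big)^\eps=\eps^{-1}(\phi U)^\eps+W_1^\eps+\eps W_2^\eps .
\]
By \eqref{eq:trace}, for $x\in\Gamma$,
\[
 W_1\cdot n=(\mathcal I\phi)\dv_\Gamma U,\qquad W_2\cdot n=\dv_\Gamma\mathcal I\widehat W .
\]
The tangential part $W_1^\top$ can be prescribed on $\Gamma$ through the choice of $\widehat W$.

\emph{Expansion of the residual.} Since $b_\eps$ is a gradient, the residual is, modulo gradients,
\[
 \partial_tw^0-\Delta w^0+((w^0+G+b_\eps)\cdot\nabla)w^0+(w^0\cdot\nabla)(G+b_\eps).
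\]
We have $L\phi=0$, and $X\cdot n=-d\dv_\Gamma X+O(d^2)$ over the support of $\chi_1$. Hence there is no term of order $\eps^{-3}$. At order $\eps^{-2}$, the normal component has the form $D\Pi$ and is removed by a pressure. The tangential component on $\Gamma$ is $LW_1^\top+\mathcal R$, where
\[
 \mathcal R=\phi^2\nabla_UU+\phi\cos\theta\,(\nabla_XU+\nabla_UX)-\phi_z\Big[\dv_\Gamma U\int_0^z\phi+z\cos\theta\dv_\Gamma X+\Delta d-G\cdot n\Big]U .
\]
We solve $LW_1^\top=-\mathcal R$ for each of the finitely many Fourier modes of $\mathcal R$. For a nonzero mode, the value at $z=0$ of the decaying solution can be prescribed. For the zero mode, it is determined by $\langle\mathcal R\rangle$. We can thus impose
\[
 W_1^\top|_{z=0}=-m\chi_1\nabla_\Gamma h_1+\sigma,\qquad\sigma=\int_0^\infty z\langle\mathcal R\rangle\dd z .
\]
All the remaining terms are negligible.

\emph{Value of the slip.} Where $\chi_1=1$, we have $U=X$. Moreover $\langle\phi_z\rangle=0$ and
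\begin{align*}
 \langle\phi^2+2\phi\cos\theta\rangle&=\tfrac12e^{-\sqrt2z}-\Re e^{-sz},\\
 \Big\langle\phi_z\Big(z\cos\theta+\int_0^z\phi\Big)\Big\rangle&=\tfrac12\Re\big[(sz-i)e^{-sz}\big].
\end{align*}
The integrals of these functions against $z$ are $\frac14$ and $-\frac12$. Hence $\sigma=\sigma(h)$ near $\Gamma\setminus\Gamma_1$.

\emph{Exact boundary values.} Let $e=W_2|_{z=0}$ on $\Gamma$. The normal terms of order one cancel by the choice of $h_1$, and
\[
 (b_\eps+w^0)|_\Gamma=(1-\chi_1)\big(\eps^{-1}X\cos\theta+m\nabla_\Gamma h_1\big)+\sigma+\eps e(t,x,\theta).
\]
The field $e$ has zero flux. Let $h_2(t,\cdot,\theta)$ be harmonic, of zero mean, with $\partial_nh_2=e\cdot n$. Then $\widetilde e=e-\nabla h_2|_\Gamma$ is tangent, and we set
\[
 w_\eps=w^0-\eps\nabla h_2(t,x,t/\eps^2)-\eps^2\curl\big(ze^{-z}\,\widetilde e\times n\big)^\eps .
\]
The two new terms remove $\eps e$ from the trace. Their contribution to $r_\eps$ is negligible: the first one has no curl and its time derivative is a gradient, and the second one is a layer of size $\eps$. Finally $|d\,w_\eps|_\infty\le C\eta_1+C'\eps$, and condition (b) holds. For $\eta_1$ small, Proposition~\ref{prop:average} gives $(1,b_\eps,g+w_\eps|_\Gamma)\to(1,0,g)$. By Remark~\ref{rem:potential}, we may take $g_\eps=g+(b_\eps+w_\eps)|_\Gamma$.
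\end{proof}

\subsection{Density of the slip velocities}\label{sec:density}

\begin{lemma}\label{lem:density}
Every admissible tangent field $g$ is a limit in $C^\infty([0,T]\times\Gamma)$ of admissible tangent fields which, in a neighborhood of $\Gamma\setminus\Gamma_0$, are finite sums $-\sum_j\sigma(h_j)$, with $h_j$ as in Proposition~\ref{prop:slip}.
\end{lemma}

\begin{proof}
We approximate $g$ by finite sums of products $\alpha(t)g_0(x)$, and write each $\alpha$ as a difference of two squares of elements of $C_c^\infty(0,T)$. Since $\sigma$ is quadratic, it suffices to treat a field $g$ independent of time, with $h_j\in\mathcal H$. The smallness of the $h_j$ is obtained afterwards by taking $M$ copies of $M^{-1/2}h_j$.

\emph{Representation on $\Gamma$.} For functions $\phi_j$ on $\Gamma$ and $\Theta=\sum_j\nabla_\Gamma\phi_j\otimes\nabla_\Gamma\phi_j$, formula \eqref{eq:slip} gives
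\[
 \sum_j\sigma(\phi_j)=\dv_\Gamma\big(\tfrac12\Theta-\tfrac18(\tr\Theta)I\big).
\]
The map $\Theta\mapsto\frac12\Theta-\frac18(\tr\Theta)I$ is invertible on symmetric tensors of the tangent plane, and a constant multiple of $I$ can be added to $\Theta$ without changing the right-hand side. By Nash's embedding theorem~\cite{Nash}, every smooth positive definite $\Theta$ has the above form. Therefore the divergence of any smooth symmetric tensor is a finite sum $\sum_j\sigma(\phi_j)$.

The operator $\xi\mapsto\dv_\Gamma(\nabla\xi+\nabla\xi^T)$ is elliptic and self-adjoint on tangent fields, and its kernel consists of the Killing fields. Let $\chi_0\in C_c^\infty(\Gamma_0)$ be non-negative and not identically zero on any component of $\Gamma$. A Killing field which vanishes on an open set vanishes on the corresponding component. Hence $\int_\Gamma\chi_0|k|^2$ is positive definite on Killing fields, and there is a Killing field $k$ such that $g+\chi_0k$ is orthogonal to all of them. It follows that $g+\chi_0k=-\sum_j\sigma(\phi_j)$ for some smooth $\phi_j$.

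\emph{Runge approximation.} We claim that the traces of $\mathcal H$ are dense in $C^\infty(\Gamma\setminus\Gamma_1)$. Let $\ell$ be a distribution on $\Gamma$, supported in $\Gamma\setminus\Gamma_1$, which annihilates them. Since $1\in\mathcal H$, there is a harmonic function $p$ with $\partial_np=\ell$, and it is smooth up to $\Gamma_1$. Green's formula gives $\int_\Gamma p\,\partial_nh=0$ for $h\in\mathcal H$. Thus $p$ is constant on $\Gamma_1$, where also $\partial_np=0$. By unique continuation, $p$ is constant and $\ell=0$, which proves the claim.

Let $\chi_2$ be smooth, equal to $1$ near $\Gamma\setminus\Gamma_0$ and to $0$ near $\overline{\Gamma_1}\cup\operatorname{supp}\chi_0$. If $h_j\in\mathcal H$ approximates $\phi_j$ on $\Gamma\setminus\Gamma_1$, then $g-\chi_2(g+\sum_j\sigma(h_j))$ is the required approximation of $g$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

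\emph{Proof of (i).} By assumption, $(\bar\nu,0,0)$ is regular. We replace it in four stages.

First, by Corollaries~\ref{cor:shear} and~\ref{cor:average}(ii), it can be replaced by $(1,0,g)$, where $g$ is the trace of a field which is divergence free in $\R^3$. In particular, $g$ has zero flux through each component of $\Gamma$.

Second, we write $g\cdot n=\dv_\Gamma Q$, with $Q=\nabla_\Gamma\Delta_\Gamma^{-1}(g\cdot n)$. We decompose $Q$ by Lemma~\ref{lem:decomp} and apply Proposition~\ref{prop:flux} to each term in turn. This is possible because $a_1$ does not depend on the current boundary datum. We obtain a new $g$ which is tangential on the whole of $\Gamma$.

Third, by Lemma~\ref{lem:density} and Corollary~\ref{cor:average}(i), we may assume that $g=-\sum_j\sigma(h_j)$ near $\Gamma\setminus\Gamma_0$. We apply Proposition~\ref{prop:slip} to each $h_j$ in turn. The resulting $g$ is compactly supported in $(0,T)\times\Gamma_0$. Its normal component is compactly supported in $(0,T)\times\Gamma_1$ and has zero integral.

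Fourth, since $\Gamma_1$ is a disc, the Poincar\'e lemma with compact supports gives $g\cdot n=\dv_\Gamma Q$, with $Q$ smooth and compactly supported in $(0,T)\times\Gamma_1$. We repeat the second stage with this $Q$. It does not modify $g$ outside $\Gamma_1$, and it yields $g\in\mathcal T$.

Only finitely many replacements have been made, each with an arbitrarily small error. This proves (i).

\medskip
\emph{Proof of (ii).} We may assume that $\rho$ is below the threshold of \ref{C5}. For any $\bar\nu\ge1$, the classical $H^1$ estimate shows that $y=\|\bar u\|^2$ satisfies
\[
 y'\le-\lambda_1\bar\nu\,y+C\bar\nu^{-3}y^3,
\]
where $\lambda_1$ is the first eigenvalue of $A$. Hence there is $t_0\in(0,T/3)$, independent of $\bar\nu$, such that $y\le2R^2$ on $[0,t_0]$ for all $u_0\in\K$. Choose $\vartheta$ so that $\bar\nu=\Lambda$ on $[t_0,2t_0]$. For $\Lambda$ large, $y'\le-\frac12\lambda_1\Lambda y$ on this interval, so that $y(2t_0)$ is as small as we wish. Once $Cy^2\le\lambda_1$, the function $y$ is non-increasing.

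Thus, for $\Lambda$ large, $(\bar\nu,0,0)$ is regular and $|\bar u(T)|_4\le\rho/4$ for all $u_0\in\K$. By (i), there is $g\in\mathcal T$ such that $(1,0,g)$ is regular and $|u(T)|_4\le\rho/2$. The solutions are then global and smooth by \ref{C5}.

\medskip
\emph{Proof of (iii).} We keep $\rho$ below the threshold of \ref{C5}. Let $\mathcal G$ be the set of $g\in\mathcal T$ such that $(1,0,g)$ is regular and $\sup_{u_0\in\K}|u(T)|_4<\rho$. Every element of $\mathcal G$ has the property stated in (ii), and we have just seen that $\mathcal G$ is not empty. By Corollary~\ref{cor:average}(i), its intersection with any finite-dimensional subspace of $\mathcal T$ is open in that subspace. In particular, the events considered below are measurable.

Let $g\in\mathcal G$. By Lemma~\ref{lem:decomp}, $g=\frac1{60}\sum_ja_j^2\tau_j$, with $\tau_j=\nabla_\Gamma\varphi_j$ and $a_j$ supported in $(0,T)\times\Gamma_0$. Let $\xi_{jk}$ be independent standard Gaussian variables. By the law of large numbers, for $M$ large,
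\[
 g^{(0)}=\sum_j\sum_{k=1}^M\frac{\xi_{jk}^2a_j^2}{60M}\,\tau_j
\]
belongs to $\mathcal G$ with probability larger than $1-\delta$.

We now replace one term of this sum by $\xi_{jk}\,\mathsf g_\eps[M^{-1/2}a_j]$. Since $\mathsf g_\eps$ is linear, Proposition~\ref{prop:weak} applies with $a=M^{-1/2}\xi_{jk}a_j$. Thus, for every value of the Gaussian variables such that $g^{(0)}\in\mathcal G$, the new field belongs to $\mathcal G$ for all sufficiently small $\eps$. By Fatou's lemma, there is a deterministic $\eps$ for which it belongs to $\mathcal G$ with probability larger than $1-\delta$.

We treat the other terms in the same way, one after the other. The final field is a linear combination of the $\xi_{jk}$ with deterministic coefficients in $\mathcal T$, and it belongs to $\mathcal G$ with probability larger than $1-\delta$. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
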